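\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,stmaryrd,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\s}{\mathbb S}
\newcommand{\Iq}{\mathcal A_Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\D}{\operatorname{Dir}}
\newcommand{\dd}[1]{\left\llbracket #1\right\rrbracket}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\etaa}{\bm{\eta}}

\begin{document}

\title[H\"older exponents and Sobolev regularity of $Q$-valued functions]
{A polynomial H\"older exponent and optimal Sobolev regularity for Dir-minimizing $Q$-valued functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interior regularity of Almgren's $Q$-valued functions on domains of any dimension $m$. There are three results:
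\begin{itemize}
\item Dir-minimizers are H\"older continuous with exponent $c(m)\,Q^{-3}$;
\item their $k$-th derivatives are locally in $L^p$ for all $p<2Q/(kQ-1)$, and this range is optimal for every $k\ge1$, $m\geq2$ and $Q\ge2$;
\item for $m\ge3$ there are homogeneous Dir-stationary functions of degree at most $CQ^{-2}$, so the planar exponent $1/Q$ cannot follow from the first variations alone.
\end{itemize}
\end{abstract}

\maketitle

\section*{Introduction}

The goal of this note is to make the regularity theory of Dir-minimizing $Q$-valued functions quantitative in dimension $m\ge3$. Almgren \cite{Alm} proved that these functions are H\"older continuous. In the form given to it by De Lellis and Spadaro \cite[Theorem 0.9]{DS}, the theorem provides an exponent $\alpha(m,Q)>0$, with $\alpha(2,Q)=1/Q$. No larger exponent is possible in any dimension, because
\begin{equation}\label{e:root}
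\C\times\R^{m-2}\ni(z,y)\longmapsto\sum_{\zeta^Q=z}\dd{\zeta}
\end{equation}
is Dir-minimizing \cite{Alm,Sp}.

For $m\ge3$ the proof in \cite{DS} is an induction on $Q$ which passes through a separation constant of size $24^{-3^Q}$. As Hirsch \cite{Hi} points out, it leaves open both the optimal exponent and an explicit one. The case $Q=2$ is an exception: there a dimension reduction gives the exponent $1/2$ (see \cite{SW,KW1}). Very recently Lee \cite{Lee} proved H\"older continuity for all Dir-stationary functions. His argument is by contradiction and its exponent is not explicit.

The state of the Sobolev theory is similar. Spadaro \cite{Sp} showed that planar minimizers have gradient in $L^p_{\rm loc}$ for every $p<2Q/(Q-1)$. In higher dimension, \cite{Sp,DS2} give some unspecified exponent $p>2$. Much more has been learned about the singular set since \cite{DS}, see \cite{FMS,DMSV,KW2}; we do not improve those results.

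\subsection*{Notation and known facts}
We keep the notation of \cite{DS}. The space $\Iq=\Iq(\R^n)$ of $Q$-points $\sum_i\dd{P_i}$ carries the metric $\cG$, and $\etaa$ denotes the barycenter. For $f=\sum_i\dd{f_i}$ on $\Omega\subset\R^m$, $m\ge2$, we write $|f|^2=\sum_i|f_i|^2$ and $\D(f,U)=\int_U|Df|^2$. We call $f$ \emph{centered} if $\etaa\circ f\equiv0$, and \emph{nontrivial} if $f\not\equiv Q\dd0$. Domains are connected. The following facts hold for every Dir-minimizing $f$.

\smallskip
(F1) \cite[Theorems 0.9, 0.11]{DS} The function $f$ is continuous, and locally $1/Q$-H\"older if $m=2$. Outside a closed set of Hausdorff dimension at most $m-2$, it is locally a sum of $Q$ harmonic functions, any two of which are identical or nowhere equal. In particular $|D^kf|^2:=\sum_i|D^kf_i|^2$ is defined almost everywhere.

\smallskip
(F2) \cite[Propositions 3.1, 3.2]{DS} Let $X\in C_c^\infty(\Omega,\R^m)$, and let $\psi\in C^\infty(\Omega\times\R^n,\R^n)$ be bounded, with bounded first derivatives and with compact support in the first variable. Then
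\begin{gather}
\int\sum_i\big\langle Df_i:D_x\psi(x,f_i)+D_u\psi(x,f_i)\,Df_i\big\rangle=0,\label{e:OV}\\
\int\langle\mathcal S:DX\rangle=0,\qquad\text{where }\mathcal S:=|Df|^2\,{\rm Id}-2\sum_iDf_i^TDf_i.\label{e:IV}
\end{gather}
A locally bounded $W^{1,2}_{\rm loc}$ function satisfying these identities is called \emph{Dir-stationary}. If $\Theta(x,r):=r^{2-m}\D(f,B_r(x))$ and $\de_\nu$ is the radial derivative from $x$, then
\begin{equation}\label{e:mono}
\Theta(x,r)-\Theta(x,s)=2\int_{B_r(x)\setminus B_s(x)}|y-x|^{2-m}\sum_i|\de_\nu f_i|^2\,dy .
\end{equation}

(F3) \cite[Proposition 3.22, Lemma 3.23]{DS} The function $\etaa\circ f$ is harmonic and $\sum_i\dd{f_i-\etaa\circ f}$ is Dir-minimizing. If $f$ is centered and nontrivial, then $\{f=Q\dd0\}$ has dimension at most $m-2$.

\smallskip
(F4) \cite[Theorem 3.15, Corollaries 3.16, 3.18]{DS} Let $f$ be centered and nontrivial, and let $h(x,r)^2>0$ be the mean of $|f|^2$ on $\de B_r(x)$. The frequency $I(x,r):=\Theta(x,r)/(|\s^{m-1}|\,h(x,r)^2)$ is nondecreasing in $r$ and equals $r\,\de_r\log h$. Hence
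\begin{equation}\label{e:growth}
(s/r)^{I(x,r)}\le h(x,s)/h(x,r)\le(s/r)^{I(x,s)}\qquad\text{for }s\le r .
\end{equation}
If $I(x,\cdot)\equiv\Lambda$ on $]0,r[$, then $f$ is $\Lambda$-homogeneous about $x$ in $B_r(x)$.

\smallskip
(F5) \cite[Proposition 3.20]{DS} Weak $W^{1,2}$ limits of minimizers are locally minimizing.

\smallskip
(F6) \cite[Theorem 3.19, Lemma 3.24 and its proof]{DS} A minimizer on $\R^m$ which does not depend on one variable is minimizing in the remaining ones. If $f$ is a centered, nontrivial, homogeneous minimizer on $\R^m$ and $f(z)=Q\dd0$ for some $z\ne0$, then there is a centered, nontrivial, homogeneous minimizer on $\R^{m-1}$ of degree $I(z,0^+)>0$.

\subsection*{The main results}
The first theorem sharpens \cite[Theorem 0.9]{DS}.

\begin{theorem}[Polynomial H\"older exponent]\label{t:holder}
There are constants $c,C>0$, depending only on $m$, with the following property. If $f:B_1\to\Iq(\R^n)$ is Dir-minimizing and $\alpha=c\,Q^{-3}$, then
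\[
\cG(f(x),f(y))\le C\,Q^3\,\D(f,B_1)^{1/2}\,|x-y|^\alpha\qquad\text{for all }x,y\in B_{1/2}.
\]
\end{theorem}

Thus the best exponent lies between $c(m)Q^{-3}$ and $Q^{-1}$. It is natural to expect that it equals $1/Q$, in other words that \eqref{e:root} is the least regular minimizer. We do not prove this, and it remains open for $m,Q\ge3$. We do prove the corresponding statement for the integrability of the derivatives, in its full range.

\begin{theorem}[Optimal Sobolev regularity]\label{t:sobolev}
Let $Q\ge2$, $k\ge1$ and $0<p<\frac{2Q}{kQ-1}$. There is $C=C(m,n,Q,k,p)$ such that every Dir-minimizing $f:B_1\to\Iq(\R^n)$ satisfies
\begin{equation}\label{e:sobolev}
\int_{B_{1/2}}|D^kf|^p\le C\,\D(f,B_1)^{p/2}.
\end{equation}
In particular, $f\in W^{1,p}_{\rm loc}$ for $1\le p<\frac{2Q}{Q-1}$, and the first jet $\sum_i\dd{(f_i,Df_i)}$ belongs to $W^{1,p}_{\rm loc}$ for $1\le p<\frac{2Q}{2Q-1}$.
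\end{theorem}

For the function \eqref{e:root}, $|D^kf|$ is a nonzero multiple of $|z|^{1/Q-k}$. So \eqref{e:sobolev} fails at $p=2Q/(kQ-1)$ whenever $n\geq2$.

The last theorem shows that a proof of the exponent $1/Q$ must use more than \eqref{e:OV} and \eqref{e:IV}. It also limits the exponent in the theorem of \cite{Lee}.

\begin{theorem}[Stationary functions of small degree]\label{t:example}
There is an absolute constant $C$ such that, for every $m\ge3$ and every $Q$, there is a nonconstant Dir-stationary function $f:\R^m\to\Iq(\R)$ which is homogeneous of some degree $\alpha\in\,]0,CQ^{-2}]$.
\end{theorem}

The three theorems are proved in Sections \ref{s:holder}, \ref{s:sobolev} and \ref{s:example}, respectively. The proof of Theorem \ref{t:holder} uses no induction on $Q$. Its new point is that an outer variation controls the energy with each sheet weighted by the number of nearby sheets, and that this weight pays for the cost of filling a loop in $\Iq$.

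Several ingredients come from earlier work. The planar filling is that of \cite[Section 3.3]{DS}. Building competitors on a generic grid by homogeneous extension is the method of Luckhaus \cite{Lu}. Outer variations of the form $\chi(|x|)Y(u)$ are combined with the monotonicity formula by Luchese \cite{Luc}, in a compactness argument for $W^{2,2}$ maps. The covering behind Theorem \ref{t:sobolev} is a version of the quantitative stratification of Cheeger and Naber \cite{CN}, which was applied to the points of multiplicity $Q$ in \cite{FMS,DMSV}. Theorem \ref{t:example} exploits the fact, observed by Hirsch and Spolaor \cite{HS}, that the inner variations of different sheets may cancel. Its use of tetrahedral symmetry follows Taubes and Wu \cite{TW}.

\section{The H\"older exponent}\label{s:holder}

In this section $C$ denotes constants which depend only on $m$. We set $\rho:=2\sqrt m$, so that the cube $S:=[-2,2]^m$ lies in $\overline{B_\rho}$. For a Dir-minimizing $f$ on $B_{2\rho}$ we write
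\[
E:=\D(f,B_{2\rho}),\qquad R:=\int_{B_{2\rho}\setminus B_1}\sum_i|\de_\nu f_i|^2 .
\]
Theorem \ref{t:holder} reduces to the following estimate.

\begin{propos}\label{p:decay}
For every $\eps>0$ there is $\beta=\beta(m,\eps)\in\,]0,\frac14]$ such that $R\le\beta\,Q^{-3}E$ implies $\D(f,B_1)\le\eps E$.
\end{propos}

\subsection{Proof of Theorem \ref{t:holder}}
Apply Proposition \ref{p:decay} with $\eps=\frac12(2\rho)^{2-m}$. If $R\le\beta Q^{-3}E$, then $\Theta(0,1)\le\frac12\Theta(0,2\rho)$. Otherwise \eqref{e:mono} gives
\[
\Theta(0,2\rho)-\Theta(0,1)\ge2(2\rho)^{2-m}R\ge2\beta Q^{-3}\,\Theta(0,2\rho).
\]
In both cases
\[
\Theta(0,1)\le(1-2\beta Q^{-3})\,\Theta(0,2\rho)\le(2\rho)^{-2\alpha}\,\Theta(0,2\rho),\qquad\alpha:=\frac{\beta}{Q^3\log(2\rho)} .
\]
Now let $f$ be Dir-minimizing in $B_1$. Rescaling and iterating, we find
\[
\Theta(x,r)\le C\,r^{2\alpha}\,\D(f,B_1)\qquad\text{for }x\in B_{3/4},\ r\le\tfrac14 .
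\]
For $T\in\Iq$ the real function $\cG(f,T)$ has gradient bounded by $|Df|$. By Morrey's lemma its $C^{0,\alpha}$ seminorm in $B_{1/2}$ is at most $C\alpha^{-1}\D(f,B_1)^{1/2}$. The choice $T=f(y)$ proves the theorem.\qed

\subsection{Two weighted estimates}
Given $T=\sum_j\dd{P_j}\in\Iq$ and $d>0$, we define the weight
\begin{equation}\label{e:N}
N(u):=\#\{j:\ |u-P_j|\le3d\},\qquad u\in\R^n .
\end{equation}
The first lemma bounds the weighted energy by the radial derivative.

\begin{lemma}\label{l:flux}
Let $f$ be Dir-minimizing in $B_{2\rho}$ and set $w:=\sum_iN(f_i)|Df_i|^2$. Then
\[
\int_{B_\rho}w\le C\,Q^{3/2}\,d\,R^{1/2}.
\]
\end{lemma}

\begin{proof}
Set $s_j(u):=|u-P_j|/(3d)$ and
\[
Y(u):=\sum_{j=1}^Q\frac{u-P_j}{\sqrt{1+s_j(u)^2}} .
\]
Then $|Y|\le3dQ$. The differential of the $j$-th term is symmetric, with eigenvalues between $(1+s_j^2)^{-3/2}$ and $1$. Therefore $DY\ge2^{-3/2}N\,{\rm Id}$.

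Let $\chi:[0,2\rho[\,\to[0,1]$ be smooth and compactly supported, with $\chi=1$ on $[0,\rho]$ and $|\chi'|\le C$. We test \eqref{e:OV} with $\psi(x,u)=\chi(|x|)Y(u)$ and obtain
\[
2^{-3/2}\int_{B_\rho}w\le-\int\chi'(|x|)\sum_i\langle\de_\nu f_i,Y(f_i)\rangle
\le C\,d\,Q\int_{B_{2\rho}\setminus B_\rho}\sum_i|\de_\nu f_i| .
\]
By the Cauchy--Schwarz inequality, the last integral is at most $C(QR)^{1/2}$.
\end{proof}

In general, filling a loop in $\Iq$ can cost $Q$ times its energy. The second lemma shows that the weight $N$ absorbs this factor.

\begin{lemma}\label{l:fill}
Let $g\in W^{1,2}(\s^1,\Iq)$ satisfy $\cG(g,T)\le d$ everywhere, and assume that
\[
W:=\int_{\s^1}\sum_iN(g_i)|g_i'|^2<\frac{d^2}{2\pi}.
\]
Then $g$ has a continuous $W^{1,2}$ extension to the closed unit disk with energy at most $W$.
\end{lemma}

\begin{proof}
By \cite[Proposition 1.5]{DS}, $g$ is a sum of cycles:
\[
g(e^{it})=\sum_l\sum_{j=0}^{q_l-1}\dd{\gamma_l(t+2\pi j)},
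\]
where $\gamma_l\in W^{1,2}_{\rm loc}(\R,\R^n)$ has period $2\pi q_l$. Thus $W=\sum_l\int_0^{2\pi q_l}N(\gamma_l)|\gamma_l'|^2$.

Let $\zeta_l$ be the harmonic extension to the disk of $e^{it}\mapsto\gamma_l(q_lt)$. Its energy is at most that of its boundary value. By \cite[Lemma 3.12]{DS}, the function $z\mapsto\sum_l\sum_{\xi^{q_l}=z}\dd{\zeta_l(\xi)}$ therefore extends $g$ with energy at most
\[
\sum_lq_l\int_0^{2\pi q_l}|\gamma_l'|^2 .
\]
It suffices to show that $N(\gamma_l)\ge q_l$ everywhere. We fix $l$ and drop the index.

We claim that, if $0<b\le2\pi q$ and $|\gamma(t)-\gamma(0)|\le d$ on $[0,b]$, then
\begin{equation}\label{e:claim}
N(\gamma(t))\ge\frac b{2\pi}\qquad\text{for all }t\in[0,b].
\end{equation}
Indeed, let $q':=\lceil b/2\pi\rceil\le q$. The points $\gamma(2\pi j)$ with $0\le j<q'$ lie on the arc $\gamma([0,b])$. They are $q'$ of the $Q$ values of $g(1)$, counted with multiplicity. An optimal matching of $g(1)$ with $T$ assigns to them $q'$ points $P_j$ with distinct indices, each at distance at most $d$. The arc has diameter at most $2d$, so all its points are within $3d$ of these $P_j$. This proves \eqref{e:claim}.

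Suppose now that $|\gamma(b)-\gamma(0)|=d$ for some $b\in\,]0,2\pi q]$, and take the first such $b$. Then \eqref{e:claim} gives
\[
d^2\le b\int_0^b|\gamma'|^2\le2\pi\int_0^bN(\gamma)|\gamma'|^2\le2\pi W<d^2,
\]
which is absurd. Hence \eqref{e:claim} applies with $b=2\pi q$, and $N(\gamma)\ge q$.
\end{proof}

\subsection{Proof of Proposition \ref{p:decay}}
We may assume $E>0$. Let $\ell\le\frac12$ be the reciprocal of an integer. We will choose first $\ell$ and then $\beta$, depending only on $m$ and $\eps$. The competitor for $f$ is built on a cubical grid of side $\ell$.

\medskip
\emph{Step 1. Choice of the grid.}
For almost every $(x,y)\in S\times S$ we have
\[
\cG(f(x),f(y))\le|x-y|\int_0^1|Df|(x+t(y-x))\,dt .
\]
Squaring and integrating, we find $y\in S$ such that $T:=f(y)$ satisfies $\int_S\cG(f,T)^2\le CE$.

For $z\in[0,\ell]^m$, let $\Gamma^j_z$ be the intersection of $S$ with the $j$-skeleton of the grid with vertices $z+\ell\Z^m$. By Fubini's theorem, for every integrable $\varphi\ge0$,
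\[
\ell^{-m}\int_{[0,\ell]^m}\Big(\ell^{m-j}\int_{\Gamma_z^j}\varphi\,d\cH^j\Big)dz=\binom mj\int_S\varphi .
\]
Chebyshev's inequality then provides a constant $C_1=C_1(m)$ such that, for a set of $z$ of relative measure at least $3/4$,
\begin{equation}\label{e:skeleton}
\ell^{m-j}\int_{\Gamma^j_z}\big(|Df|^2+\cG(f,T)^2\big)\,d\cH^j\le C_1E\qquad\text{for }j=1,\dots,m-1 .
\end{equation}
We set
\[
d:=(2C_1\ell^{-m}E)^{1/2},
\]
and define $N$ by \eqref{e:N} and $w$ as in Lemma \ref{l:flux}. Note that $T$, $d$ and $w$ do not depend on $z$. By that lemma and the assumption on $R$, we can choose $z$ satisfying \eqref{e:skeleton} and also
\begin{equation}\label{e:wskeleton}
\ell^{m-1}\int_{\Gamma^1_z}w\,d\cH^1\le C\,Q^{3/2}d\,R^{1/2}\le C\,\ell^{-m/2}\beta^{1/2}E .
\end{equation}
Discarding a null set of $z$, we may assume in addition that $f$ is $W^{1,2}$ on each face of the grid in $S$, and that its tangential derivatives there are the restrictions of $Df$.

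On each edge $e\subset S$, the bound \eqref{e:skeleton} with $j=1$ yields
\begin{equation}\label{e:sup}
\max_e\cG(f,T)^2\le\frac2\ell\int_e\cG(f,T)^2+2\ell\int_e|Df|^2\le d^2 .
\end{equation}

Finally, consider the cubes $z+[-L\ell,L\ell]^m$ with $L$ an integer and $1/\ell<L<2/\ell$. They contain $B_1$, they are contained in $S$, and their boundaries are disjoint. There are at least $1/(2\ell)$ of them. By \eqref{e:skeleton}, one of them, which we call $K$, satisfies
\begin{equation}\label{e:boundary}
b_j:=\ell^{m-j}\sum_{F\subset\de K,\ \dim F=j}\D(f,F)\le C\,\ell\,E\qquad\text{for }j=2,\dots,m-1 .
\end{equation}
Here $F$ ranges over the faces of the grid, and $\D(\cdot,F)$ is the tangential energy.

\medskip
\emph{Step 2. The competitor.}
We set $g:=f$ on $\de K$ and on all the edges of $K$. A face of $K$ will be called \emph{inner} if it is not contained in $\de K$.

Let $F$ be an inner $2$-face. We identify $F$ with the unit disk by a dilation and a fixed biLipschitz map. Then $f|_{\de F}$ becomes a loop which, by \eqref{e:sup}, stays within distance $d$ of $T$. By \eqref{e:wskeleton}, its weighted energy is at most
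\[
C\,\ell\int_{\de F}w\le C\,\ell^{2-3m/2}\beta^{1/2}E .
\]
If $\beta$ is small enough, depending only on $m$ and $\ell$, this is less than $d^2/(2\pi)$. Lemma \ref{l:fill} then defines $g$ on $F$, with
\begin{equation}\label{e:twoface}
\D(g,F)\le C\,\ell\int_{\de F}w .
\end{equation}

On the inner faces $F$ of dimension $j=3,\dots,m$ we proceed recursively: $g|_F$ is the $0$-homogeneous extension of $g|_{\de F}$ from the center of $F$. Since $\int_0^1t^{j-3}dt\le1$, this extension is $W^{1,2}$ and
\begin{equation}\label{e:cone}
\D(g,F)\le C\,\ell\,\D(g,\de F).
\end{equation}
At each stage the traces on common faces agree, by construction and because $f$ is continuous. Hence $g\in W^{1,2}(K,\Iq)$ and $g=f$ on $\de K$.

\medskip
\emph{Step 3. Conclusion.}
Let $a_j$ be $\ell^{m-j}$ times the total energy of $g$ on the inner $j$-faces, so that $a_m=\D(g,K)$. Each face is contained in at most $2m$ faces of the next dimension. So \eqref{e:twoface}, \eqref{e:wskeleton} and \eqref{e:cone} give
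\[
a_2\le C\,\ell^{-m/2}\beta^{1/2}E,\qquad a_j\le C\,(a_{j-1}+b_{j-1})\quad\text{for }3\le j\le m .
\]
By \eqref{e:boundary} and the minimality of $f$,
\[
\D(f,B_1)\le\D(f,K)\le\D(g,K)\le C\big(\ell+\ell^{-m/2}\beta^{1/2}\big)E .
\]
We choose $\ell$ with $C\ell\le\eps/2$. Then we choose $\beta$ so small that Step 2 applies and $C\ell^{-m/2}\beta^{1/2}\le\eps/2$.\qed

\section{Optimal Sobolev regularity}\label{s:sobolev}

We prove \eqref{e:sobolev} by induction on $Q$. For $Q=1$ it holds for all $p>0$, by the interior estimates for harmonic functions. Fix $Q\ge2$, $k\geq1$ and $0<p<2Q/(kQ-1)$. This upper bound decreases with $Q$, so we may assume \eqref{e:sobolev}, with the same $k$ and $p$, for functions with fewer than $Q$ values.

By (F3) it is enough to treat centered, nontrivial minimizers, and all functions $f$ in this section are of this kind. Unless stated otherwise, constants may now depend on $m,n,Q,k,p$.

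We say that $(Z,r,M)$ is \emph{$\Lambda$-admissible} for $f$ if $Z$ is a Borel set of diameter at most $r/10$ and
\[
\overline{B_r(x)}\subset\Omega,\qquad I(x,r)\le\Lambda,\qquad h(x,r)\le M\qquad\text{for all }x\in Z .
\]
The core of the proof is an estimate under a frequency bound.

\begin{propos}\label{p:bounded}
For every $\Lambda>0$ there is a constant $A(\Lambda)$ such that, for every $f$ and every $\Lambda$-admissible triple $(Z,r,M)$,
\begin{equation}\label{e:bounded}
\int_Z|D^kf|^p\le A(\Lambda)\,r^{m-kp}M^p .
\end{equation}
\end{propos}

\subsection{Preparatory lemmas}
The induction hypothesis is used only in the first lemma.

\begin{lemma}[Small frequency]\label{l:split}
There is $\tau>0$ such that $I(x,r)\le\tau$ implies
\[
\int_{B_{r/4}(x)}|D^kf|^p\le C\,r^{m-kp}\,\Theta(x,r)^{p/2}\le C\,r^{m-kp}\,h(x,r)^p .
\]
\end{lemma}

\begin{proof}
Normalize $x=0$, $r=1$ and $h(0,1)=1$. Then $\D(f,B_1)\le C\tau$, and Theorem \ref{t:holder} gives $\cG(f,f(0))\le C\sqrt\tau$ on $\overline{B_{1/2}}$. By \eqref{e:growth}, $h(0,\frac12)\ge2^{-\tau}$. Hence $|f(0)|\ge\frac14$ if $\tau$ is small.

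Since $f(0)$ has barycenter $0$, its support has diameter at least $1/(4\sqrt Q)$. It therefore consists of two nonempty groups at distance at least $1/(4Q^{3/2})$ from each other. For small $\tau$, it follows that $f$ is the sum in $B_{1/2}$ of two functions with fewer values and disjoint ranges. Both are Dir-minimizing, and the induction hypothesis applies to them.
\end{proof}

The assertion about $Q=2$ in the next lemma is known (see \cite{SW,KW1}). We include its short proof.

\begin{lemma}[Homogeneous minimizers]\label{l:cones}
Let $g:\R^m\to\Iq$ be a centered, nontrivial minimizer which is homogeneous of degree $\Lambda>0$. Suppose that $g$ is invariant under translations along a linear subspace $V$. Then $\dim V\le m-2$. If $\dim V=m-2$, or if $Q=2$, then $\Lambda\ge1/Q$.
\end{lemma}

\begin{proof}
We have $g=Q\dd0$ on $V$, so $\dim V\le m-2$ by (F3). If equality holds, $g$ is a planar minimizer by (F6), and $\Lambda\ge1/Q$ by (F1).

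For $Q=2$ we argue by induction on $m$; the case $m=2$ has just been treated. Let $m\ge3$ and suppose that $g(z)=2\dd0$ for some $z\ne0$. By (F6) and the induction, $I(z,0^+)\ge\frac12$. For $r\ge1$, \eqref{e:growth} and the homogeneity of $g$ give $r^{1/2}h(z,1)\le h(z,r)\le C(g,z)\,r^\Lambda$. Hence $\Lambda\ge\frac12$.

If there is no such $z$, then $g=\dd u+\dd{-u}$ on the simply connected set $\R^m\setminus\{0\}$, with $u$ harmonic. The singularity of $u$ at the origin is removable, and so $\Lambda\ge1$.
\end{proof}

We set $\kappa(\Lambda):=m-2$ if $\Lambda\ge1/Q$, and $\kappa(\Lambda):=m-3$ otherwise.

\begin{lemma}[Pinched points]\label{l:pinch}
Given $\Lambda>0$ and $\theta\in\,]0,1[$, the following holds for all sufficiently small $\delta>0$, independently of $f$. Let $P$ be a set of diameter at most $1/10$ such that
\[
\overline{B_1(x)}\subset\Omega\quad\text{and}\quad\Lambda-\delta\le I(x,\delta)\le I(x,1)\le\Lambda+\delta\qquad\text{for all }x\in P .
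\]
If $\Lambda<1/Q$ and either $m=2$ or $Q=2$, then $P$ is empty. In all other cases, $P$ lies in the $\theta$-neighborhood of an affine subspace of dimension $\kappa(\Lambda)$.
\end{lemma}

\begin{proof}
Suppose that $f_l$, $P_l$ and $\delta_l\to0$ violate the statement. The sets $P_l$ are nonempty, so we may assume $0\in P_l$ and $h_{f_l}(0,1)=1$. The energies in $B_1$ are then bounded. By Theorem \ref{t:holder} and (F5), a subsequence converges locally uniformly in $B_1$ to a centered function $f$, which is minimizing in $B_{2/3}$. We may also assume that $\overline{P_l}$ converges in the Hausdorff distance to a compact set $P\subset\overline{B_{1/10}}$ containing $0$.

Passing to the limit in \eqref{e:growth}, we get $h_f(0,\frac12)=2^{-\Lambda}$ and
\[
h_f(x,s)=(2s)^\Lambda\,h_f(x,\tfrac12)\qquad\text{for }x\in P,\ 0<s\le\tfrac12 .
\]
So $f$ is nontrivial. By (F4), it is $\Lambda$-homogeneous about $x$ in $B_{1/2}(x)$ for each $x\in P$. Let $g$ be the homogeneous extension of $f|_{B_{1/2}}$ to $\R^m$. It is minimizing, by scaling.

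Fix $x\in P$. At each regular point $y\in B_{1/4}$, every sheet of $g$ satisfies the two Euler relations
\[
Dg_i(y)\,y=\Lambda\,g_i(y)=Dg_i(y)\,(y-x).
\]
Thus $Dg_i\,x=0$ almost everywhere in $B_{1/4}$, and by homogeneity almost everywhere in $\R^m$. Hence $g$ is invariant along the linear span $V$ of $P$.

If $\Lambda<1/Q$ and $m=2$ or $Q=2$, this contradicts Lemma \ref{l:cones}. In the other cases that lemma gives $\dim V\le\kappa(\Lambda)$. But $P_l$ lies in the $\theta$-neighborhood of $V$ for large $l$, which is again a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{p:bounded}}
If the statement holds for one value of $\Lambda$, it holds for all smaller ones. By Lemma \ref{l:split}, it holds for $\Lambda=\tau$. So it is enough to find, for every $\Lambda\ge\tau$, a number $\delta\in\,]0,\Lambda[$ such that the statement for $\Lambda-\delta$ implies the statement for $\Lambda+\delta$.

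\medskip
\emph{Step 1. Choice of the parameters.}
Suppose first that we are not in the case in which Lemma \ref{l:pinch} gives $P=\emptyset$. Write $\kappa=\kappa(\Lambda)$. We claim that
\begin{equation}\label{e:sigma}
\sigma:=m-\kappa-p\,(k-\Lambda)>0 .
\end{equation}
If $\Lambda\ge1/Q$, then $\sigma\ge2-p(k-1/Q)>0$ by the assumption on $p$. If $\Lambda<1/Q$, then $Q\ge3$. In this case $kp<2kQ/(kQ-1)\le3=m-\kappa$, which proves \eqref{e:sigma}.

A set of diameter at most $1/10$ in the $\theta$-neighborhood of a $\kappa$-plane can be covered by $C_2\theta^{-\kappa}$ cubes of diameter $\theta/10$, where $C_2=C_2(m)$. We fix $\theta\in\,]0,1[$ with $C_2\theta^{\sigma/2}\le\frac12$. Then we fix $\delta<\min\{\theta,\Lambda,\sigma/(2p)\}$ as in Lemma \ref{l:pinch}.

In the case in which that lemma gives $P=\emptyset$, we simply take $\theta=\frac12$ and a corresponding $\delta<\min\{\theta,\Lambda\}$.

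\medskip
\emph{Step 2. Induction on the number of scales.}
Say that a $(\Lambda+\delta)$-admissible triple $(Z,r,M)$ has \emph{depth $j$} if $I(x,\theta^jr)\le\tau$ for all $x\in Z$. We show that \eqref{e:bounded} holds for such triples with a constant $A$ independent of $j$. For $j=0$ it holds with some constant $A_0$, by Lemma \ref{l:split}.

Let $j\ge1$ and assume the estimate for depth $j-1$. Rescale so that $r=1$, and set
\[
P:=\{x\in Z:\ I(x,\delta)\ge\Lambda-\delta\}.
\]
We split $Z\setminus P$ into $C\delta^{-m}$ Borel sets $Z'$ of diameter at most $\delta/10$. Each triple $(Z',\delta,M)$ is $(\Lambda-\delta)$-admissible. The statement for $\Lambda-\delta$ gives
\[
\int_{Z\setminus P}|D^kf|^p\le A_1M^p,
\]
with $A_1$ independent of $j$.

By Lemma \ref{l:pinch}, $P$ is either empty or a union of at most $C_2\theta^{-\kappa}$ Borel sets $P'$ of diameter at most $\theta/10$. Since $\delta<\theta$, \eqref{e:growth} gives $h(x,\theta)\le\theta^{\Lambda-\delta}M$ on $P$. Thus each triple $(P',\theta,\theta^{\Lambda-\delta}M)$ is $(\Lambda+\delta)$-admissible and has depth $j-1$. Therefore
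\[
\int_P|D^kf|^p\le C_2\,\theta^{-\kappa}\,A\,\theta^{m-kp}\,\theta^{p(\Lambda-\delta)}M^p
=C_2\,\theta^{\sigma-p\delta}A\,M^p\le\tfrac12A\,M^p .
\]
The induction closes with $A:=\max\{A_0,2A_1\}$.

\medskip
\emph{Step 3. Conclusion.}
If $f(x)\ne Q\dd0$, then $I(x,0^+)=0$ by \eqref{e:growth}. By (F3), this is the case for almost every $x$. So, for any $(\Lambda+\delta)$-admissible triple, the sets $\{x\in Z:I(x,\theta^jr)\le\tau\}$ increase to a subset of $Z$ of full measure. Step 2 and monotone convergence prove the statement for $\Lambda+\delta$.\qed

\subsection{Proof of Theorem \ref{t:sobolev}}
Normalize $\D(f,B_1)=1$ and set $r_j:=2^{-j-2}$. The points of $B_{1/2}$ with $I(x,r_0)\le\tau$ are covered by a bounded number of balls $B_{r_0/4}(x)$ centered at such points. By Lemma \ref{l:split}, they contribute at most $C$ to the integral in \eqref{e:sobolev}.

At the other points of $B_{1/2}$ we have $h(x,r_0)^2\le C\,\Theta(x,r_0)/\tau\le C$. Let $Z_j$ be the set of those for which $j\ge0$ is the least integer with $I(x,r_j)\le k+1$. Almost all of these points belong to some $Z_j$. By \eqref{e:growth}, $h(x,r_j)\le Cr_j^{k+1}$ on $Z_j$.

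We split $Z_j$ into $Cr_j^{-m}$ Borel sets of diameter at most $r_j/10$ and apply Proposition \ref{p:bounded} with $\Lambda=k+1$. This gives
\[
\int_{Z_j}|D^kf|^p\le C\,r_j^{-m}\,r_j^{m-kp}\,r_j^{(k+1)p}=C\,r_j^p .
\]
Summing over $j$ proves \eqref{e:sobolev}.

It remains to consider the first jet. Its distance from a fixed $Q$-point is locally Lipschitz on the regular set, with gradient bounded by $|Df|+|D^2f|$. The singular set is closed and $\cH^{m-1}$-negligible, so almost every line parallel to a coordinate axis avoids it. Hence \eqref{e:sobolev}, for $k=1$ and $k=2$, shows that the jet is in $W^{1,p}_{\rm loc}$ for $1\le p<2Q/(2Q-1)$.\qed

\section{Stationary functions of small degree}\label{s:example}

This section is devoted to Theorem \ref{t:example}. Adding dummy variables and adding zero sheets both preserve stationarity, and linear functions take care of bounded $Q$. So it suffices to treat $m=3$ and $Q=24J$ with $J\ge3$.

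\subsection{The construction}
Let $\mathcal V\subset\s^2$ be the set of vertices of a regular tetrahedron, and let $G$ be its group of $12$ rotations. The double cover of $\s^2$ branched over $\mathcal V$ is a complex torus $\C/(\Z\omega_1+\Z\omega_2)$. Set
\[
\Sigma:=\C/(\Z J\omega_1+\Z\omega_2).
\]
The induced holomorphic map $\varpi:\Sigma\to\s^2$ has degree $2J$. Its branch points are simple and lie over $\mathcal V$.

We give $\Sigma$ the pull-back of the round metric. This is a smooth multiple of the flat metric, vanishing at finitely many points. Minimize the Rayleigh quotient among functions of mean zero. We obtain $\lambda>0$ and a nonconstant function $\phi$, smooth in the flat coordinates, which solves $-\Delta\phi=\lambda\phi$ away from the branch points.

To estimate $\lambda$, write the points of $\C$ as $s\omega_1+t\omega_2$ and test with $\cos(2\pi s/J)$. The area measure is invariant under $s\mapsto s+1$ and has total mass $8\pi J$. So the test function has mean zero, and the integral of its square is $4\pi J$. By conformal invariance its Dirichlet integral is at most $C/J$. Hence $\lambda\le CJ^{-2}$.

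Let $\alpha>0$ solve $\alpha(\alpha+1)=\lambda$, so that $\alpha\le CJ^{-2}$. Counting preimages with multiplicity, we define
\[
g(x):=\sum_{\varpi(\xi)=x/|x|}\dd{|x|^\alpha\phi(\xi)},\qquad f(x):=\sum_{O\in G}g(Ox),
\]
with $f(0):=Q\dd0$. The function $f$ is $24J$-valued, continuous, nonconstant, $\alpha$-homogeneous and $G$-invariant.

Away from the four closed rays through $\mathcal V$, $f$ is locally a sum of harmonic functions. Since the branch points are simple,
\begin{equation}\label{e:gradient}
|Df(x)|\le C_J\,|x|^{\alpha-1}\operatorname{dist}(x/|x|,\mathcal V)^{-1/2}.
\end{equation}
In particular $f\in W^{1,2}_{\rm loc}$.

\subsection{Proof of stationarity}
The identities \eqref{e:OV} and \eqref{e:IV} hold for test fields supported away from the rays. The rays have zero $2$-capacity and $f$ is locally bounded, so a cutoff argument gives \eqref{e:OV} in general.

We turn to \eqref{e:IV}. Cutting off $X$ in $B_r$ produces an error of order $r^{-1}\D(f,B_r)=O(r^{2\alpha})$. Using also a partition of unity, we may therefore assume that $X$ is supported away from the origin, in a thin circular cone around the ray through one vertex $v$.

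The tensor $\mathcal S$ is invariant under the rotation of order three about $v$. So we may replace $X$ by its average under the group generated by this rotation. Then $X$ is parallel to $v$ along the ray, and we can write
\[
X(x)=a(x)\,x+X'(x),
\]
where $a\in C_c^\infty$ and $X'$ vanishes on the ray.

Let $U_\eps$ be the circular cone of opening $\eps$ around the ray, and let $\mathbf n$ be its unit normal. Since $\mathcal S$ is locally integrable and divergence free off the rays,
\[
\Big|\int\langle\mathcal S:DX\rangle\Big|\le\limsup_{\eps\downarrow0}\int_{\de U_\eps}|\langle\mathcal SX,\mathbf n\rangle| .
\]
On $\de U_\eps$, \eqref{e:gradient} gives $|\mathcal SX'|=O(1)$. Moreover $\mathbf n\perp x$, so by homogeneity
\[
\langle\mathcal Sx,\mathbf n\rangle=-2\alpha\sum_if_i\,\de_{\mathbf n}f_i=O(\eps^{-1/2})
\]
on the support of $X$. The part of $\de U_\eps$ in this support has area $O(\eps)$. The boundary integral thus tends to zero, which proves \eqref{e:IV} and Theorem \ref{t:example}.\qed

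\end{document}
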